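\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ttimes}{\mathbin{\tilde\times}}
\newcommand{\tbox}{\mathbin{\tilde\boxtimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}

\title{The mod $p$ Satake category and the unit group of its Tannakian monoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

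\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. Cass showed that the equivariant perverse $\Fp$-sheaves on the affine Grassmannian of $G$ are the representations of an affine monoid scheme $M_G$. We determine this abelian category: it is the category of representations of a quiver without relations, whose vertices are the dominant cocharacters and which has $|k|$ arrows from $\lambda$ to $\mu$ whenever $\lambda<\mu$. We also determine the unit group of $M_G$. It is the Galois group of the graded difference modules over an explicit polynomial ring.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$, with affine Grassmannian $\Gr$ and positive loop group $L^+G$. For a prime $\ell$ invertible in $k$, the geometric Satake equivalence \cite{BD, MV} identifies the $L^+G$-equivariant perverse $\mathbb F_\ell$-sheaves on $\Gr$ with the representations of the Langlands dual group. Its proof has two parts. One shows that the sheaves form a Tannakian category, and one then computes the Tannakian group.

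When $k$ has characteristic $p>0$, Cass \cite{Ca} carried out the analogue of the first part for the category $\cP$ of equivariant perverse $\Fp$-sheaves, which geometrizes the mod $p$ spherical Hecke algebra. He obtained an equivalence of symmetric monoidal categories
\[
\cP\xrightarrow{\ \cong\ }\Rep_{\Fp}(M_G),
\]
where $M_G$ is an affine monoid scheme over $\Fp$. He also found the simple objects. They are the shifted constant sheaves $\IC_\mu$ on the Schubert varieties, and $\IC_\lambda*\IC_\mu=\IC_{\lambda+\mu}$. The rest of the structure of $M_G$ lies in the extensions. These are studied in \cite[\S6]{Ca}, and Cass and P\'epin \cite{CP} obtained further information on $M_G$ from constant term functors. To our knowledge, however, neither the abelian category $\cP$ nor the group that replaces the dual group, namely the unit group $M_G^\times$, has been identified. In this article we identify both, for all $G$ and all $p$.

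\bigskip
Our first result is that $\Ext^2$ vanishes on $\cP$ and that
\[
\dim_{\Fp}\Ext^1_{\cP}(\IC_\lambda,\IC_\mu)=
\begin{cases}|k|&\text{if }\lambda<\mu,\\ 0&\text{otherwise}\end{cases}
\]
(Theorem \ref{A}). Hence $\cP$ is the category of representations of a quiver, and $\cO(M_G)$ is its path coalgebra (Corollary \ref{quiver}). As an abelian category, $\cP$ depends only on $p$, on the dominance order, and on the cardinality of $k$.

For the second result, let $T$ be a maximal torus and let $\alpha_i$ $(i\in I)$ be the simple coroots. Consider the ring
\[
\cZ=k[x_{i,n}\mid i\in I,\ n\geq1].
\]
We grade it by $X_*(T)$, placing $x_{i,n}$ in $\cZ_{\alpha_i}$. Let $\sigma$ be the ring endomorphism that is the $p$-th power on $k$ and sends $x_{i,n}$ to $x_{i,pn}$. We construct an equivalence of tensor categories
\[
\Rep_{\Fp}(M_G^\times)\xrightarrow{\ \cong\ }
\{\text{finite free graded $\cZ$-modules $D$ with }\sigma^*D\cong D\}
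\]
(Theorem \ref{B}). Thus $M_G^\times$ is the semidirect product of the dual torus with a pro-unipotent difference Galois group. The extensions attached to a simple coroot form a copy of the Artin--Schreier group $H^1(k((t)),\Fp)$. Together the two theorems give the coalgebra $\cO(M_G)$ and its localization $\cO(M_G^\times)$ as a Hopf algebra. We do not give a presentation of the algebra $\cO(M_G)$ before localization.

\bigskip
We embed the singular Schubert varieties in a smooth variety and apply the Riemann--Hilbert correspondence of Emerton and Kisin \cite{EK}, in the form with supports given by Ohkawa \cite{Oh}. Objects of $\cP$ become equivariant $F$-modules in the sense of Lyubeznik \cite{Ly}. The main point is that every surjection between these modules splits, $\cO$-linearly and equivariantly, over each coherent equivariant submodule. The obstruction is fixed by Frobenius, while loop rotation places it in negative degrees, where Frobenius has no fixed vectors. All extensions are then computed by invariant local cohomology classes, and in the limit of large cocharacters these classes form the ring $\cZ$.

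Several geometric ingredients are due to others. Local cohomology modules of classical Schubert varieties were studied by Lauritzen, Raben-Pedersen and Thomsen \cite{LRT}. The description of the canonical sheaf used in Section 3 is due to Beilinson--Drinfeld \cite{BD} and Zhu \cite{Zh}; we include an argument valid for every $p$. The functions on transversal slices and the multiplication of slices used in Section 5 come from \cite{KWWY} and \cite{BFN}. Our functor to $\cZ$-modules is analogous to the functor of invariant sections at the critical level in \cite{BD}, with $\cZ$ in the place of the Feigin--Frenkel center.

\bigskip
The article is arranged as follows. Section 2 collects what we use about Schubert varieties, the category $\cP$ and unit $F$-modules. In Section 3 we compute the degrees of local cohomology and construct an invariant class for each pair $\lambda\leq\mu$. In Section 4 we determine the abelian category. In subsection \ref{s51} we state the theorem on the unit group, in subsection \ref{s52} we define the convolution of invariant classes, and in subsection \ref{s53} we compute the ring that they form. The proof is completed in subsection \ref{s54}, and subsection \ref{s55} removes a simplifying assumption on $G$.

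\subsection*{Conventions}

The field $k$ is algebraically closed of characteristic $p>0$, and $F$ is the absolute Frobenius. Until subsection \ref{s55}, the derived group of $G$ is assumed simply connected. We fix opposite Borel subgroups $TU$ and $TU^-$, and write $a,b$ for roots. Let $\Lambda=X_*(T)$ and let $\Lambda^+$ be the set of dominant cocharacters. We write $\lambda\leq\mu$ if $\alpha=\mu-\lambda$ equals $\sum\ell_i\alpha_i$ with integers $\ell_i\geq0$, and then put $|\alpha|=\sum\ell_i$. For $\mu\in\Lambda^+$, the orbit $\Gr_\mu=L^+G\cdot t^\mu$ has dimension $d_\mu=\langle2\rho,\mu\rangle$, and $X_\mu$ denotes its reduced closure.

The word \emph{weight} refers to the action of $T$, and \emph{degree} to the action of loop rotation. The sign is chosen so that the function taking the coefficient of $t^{-n}$ has degree $n$. Functions on $L^+G$ therefore have degrees $\leq0$. Frobenius multiplies degrees by $p$. Representations are finite-dimensional, and $\Ext$ groups in $\cP$ are those of Yoneda.

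\section{Preliminaries}

\subsection{Schubert varieties and the Satake category}

The variety $X_\mu$ is the union of the orbits $\Gr_\lambda$ with $\lambda\leq\mu$, and $d_\mu-d_\lambda=2|\mu-\lambda|$. In particular the boundary of an orbit has codimension at least $2$.

\begin{theo}\label{schubert}
Let $\mu,\mu'\in\Lambda^+$.
\begin{enumerate}
\item The variety $X_\mu$ is normal, Cohen--Macaulay and Frobenius split, and $H^j(X_\mu,\cO)=0$ for $j>0$.
\item The convolution map $m:X_\mu\ttimes X_{\mu'}\to X_{\mu+\mu'}$ is an isomorphism over $\Gr_{\mu+\mu'}$, and $Rm_*\cO=\cO$.
\item Taking degrees on the Schubert curves in $X_\mu$ identifies $\mathrm{Pic}(X_\mu)$ with the free abelian group on these curves.
\end{enumerate}
\end{theo}

\begin{proof}
See \cite{Fa}, \cite{PR} and \cite[\S4]{FHLR}. The last assertion of (2) holds because the source and the target have a common Demazure resolution, and Demazure resolutions are rational.
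\end{proof}

Perversity of $\Fp$-sheaves is understood in the sense of Gabber \cite{Ga}. Let $\cP$ be the category of $L^+G$-equivariant constructible perverse $\Fp$-sheaves on $\Gr$.

\begin{theo}[Cass \cite{Ca}]\label{cass}
The category $\cP$ is abelian and its objects have finite length. Its simple objects are the sheaves $\IC_\mu=(\Fp)_{X_\mu}[d_\mu]$. Convolution is exact and makes $\cP$ symmetric monoidal, the commutativity constraint being given by fusion. One has $\IC_\lambda*\IC_\mu=\IC_{\lambda+\mu}$. Total cohomology induces a symmetric monoidal equivalence $\cP\cong\Rep_{\Fp}(M_G)$, under which each $\IC_\mu$ has dimension one.
\end{theo}

Gabber's $t$-structure is also defined on non-constructible complexes. If $Y$ is a Cohen--Macaulay closed subvariety of dimension $d$ in some variety, then $\cO_Y[d]$ lies in ${}^pD^{\geq0}$, by the vanishing of local cohomology below the depth. Hence
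\begin{equation}\label{neg}
\Hom(\cF,\cO_Y[d-j])=0\qquad\text{for }\cF\in{}^pD^{\leq0}\text{ and }j>0.
\end{equation}
This holds \'etale locally as well, so morphisms $\cF\to\cO_Y[d]$ can be glued in the \'etale topology.

\subsection{Equivariant unit $F$-modules}

Let $X$ be a finite union of Schubert varieties, large enough to support the objects under discussion. A faithful representation of $G$ embeds $X$ as a closed subscheme of a finite disjoint union $P$ of ordinary Grassmannians. The embedding is equivariant for loop rotation and for $K=G(k[t]/t^N)$, where $N$ is large.

A unit $F$-module on $P$ is a quasi-coherent sheaf $E$ with an isomorphism $\theta:F^*E\to E$. Let $\pi:P_{\text{\'et}}\to P_{\mathrm{Zar}}$ be the projection. By \cite[11.3, 11.5.4]{EK} and \cite[\S4.3, \S5.1]{Oh}, the functor
\[
\mathsf M(\cF)=R\pi_*R\underline{\Hom}(\cF,\cO_{P_{\text{\'et}}})[\dim P]
\]
is an anti-equivalence from constructible perverse sheaves on $X$ to locally finitely generated unit $F$-modules supported on $X$. It is compatible with smooth pullback. It therefore matches the objects of $\cP$ supported on $X$ (see \cite[\S3]{Ca}) with the category $\mathcal C$ of $K$-equivariant such modules. We write $\Hom_K$ and $\Ext^1_K$ for the groups computed among $K$-equivariant quasi-coherent $\cO_P$-modules, with no Frobenius structure.

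If $X_\mu$ has codimension $c_\mu$ in $P$, put
\[
R_\mu=\underline{\Ext}^{c_\mu}(\cO_{X_\mu},\cO_P),\qquad
L_\mu=\mathsf M(\IC_\mu)=\mathcal H^{c_\mu}_{X_\mu}(\cO_P).
\]
The surjection $F^*\cO_{X_\mu}\to\cO_{X_\mu}$ induces an injection $\beta:R_\mu\to F^*R_\mu$, and $L_\mu$ is the union of the chain $R_\mu\subset F^*R_\mu\subset F^{2*}R_\mu\subset\cdots$. For $E\in\mathcal C$, the formula $\Phi(x)=\theta\circ F^*x\circ\beta$ defines a $p$-linear operator on $\Hom(R_\mu,E)$, on $\Ext^1(R_\mu,E)$ and on their equivariant versions. We have
\begin{equation}\label{fixed}
\Hom_{\mathcal C}(L_\mu,E)=\Hom_K(R_\mu,E)^{\Phi=1}.
\end{equation}
Since $X_\mu$ is Cohen--Macaulay, $R\underline{\Hom}(R_\mu,\cO_P)=\cO_{X_\mu}[-c_\mu]$. Adjunction now gives
\begin{equation}\label{adj}
\Ext^j_{\cO_P}(R_\mu,\mathsf M(\cF))=\Hom(\cF,\cO_{X_\mu}[d_\mu+j]),
\end{equation}
and $\Phi$ corresponds to composition with the Frobenius of $\cO_{X_\mu}$.

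\begin{defi}
For $\cF\in\cP$ and $\mu\in\Lambda^+$, put
\[
h_\mu(\cF)=\Hom(\cF,\cO_{X_\mu}[d_\mu])^K=\Hom_K(R_\mu,\mathsf M(\cF)).
\]
This is a $k$-vector space with a $p$-linear operator $F$, and it does not depend on $X$, $P$ or $N$. We also put
\[
H_{\lambda,\mu}=h_\mu(\IC_\lambda)=H^{d_\mu-d_\lambda}_{X_\lambda\cap X_\mu}(X_\mu,\cO)^K,
\]
and write $1_\mu$ for the element $1$ of $H_{\mu,\mu}=k$.
\end{defi}

\subsection{A comparison lemma}

\begin{lemm}\label{compare}
Let $\Theta:\mathcal A\to\mathcal B$ be an exact functor between abelian categories whose objects have finite length. Suppose that $\Theta$ induces a bijection on isomorphism classes of simple objects, and bijections on $\Hom$ and $\Ext^1$ between simple objects. If $\Ext^2$ vanishes on $\mathcal A$, then $\Theta$ is an equivalence.
\end{lemm}

\begin{proof}
The functor is trivially injective on $\Ext^2$. By induction on lengths and the five lemma, it is bijective on $\Hom$ and $\Ext^1$ for all pairs of objects. Its essential image contains the simple objects and is closed under extensions.
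\end{proof}

\section{Local cohomology of Schubert varieties}

In this section, until Proposition \ref{nofixed}, we fix dominant cocharacters $\lambda\leq\mu$ and put $\alpha=\mu-\lambda$ and $c=2|\alpha|$.

We first recall the transversal slice. For an algebraic group $H$, let $H_1$ be the kernel of $H(k[[t^{-1}]])\to H$, and let $L^{--}H=H_1\cap H(k[t^{-1}])$. The group $\Gamma_\lambda=t^\lambda L^{--}G\,t^{-\lambda}$ acts simply transitively on an open neighborhood of $t^\lambda$ in $\Gr$. Since $G_1=U_1T_1U_1^-$, each element of $\Gamma_\lambda$ has a unique Gauss decomposition
\[
u\,\delta\,u^-,\qquad u\in t^\lambda U_1t^{-\lambda},\quad \delta\in T_1,\quad u^-\in t^\lambda U_1^-t^{-\lambda}\subset U_1^-.
\]
We call $\delta$ its \emph{Cartan part}. Let $V\subset L^+U$ be the product of the affine root groups $U_a(kt^j)$ with $a>0$ and $0\leq j<\langle a,\lambda\rangle$. It is a group, isomorphic as a variety to $\mathbb A^{d_\lambda}$, and multiplication gives $t^\lambda U_1t^{-\lambda}=V\times U_1$. Hence $\Gamma_\lambda=V\times(\Gamma_\lambda\cap L^{--}G)$, and
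\[
X_\mu\cap\Gamma_\lambda t^\lambda=V\times W,\qquad
W=X_\mu\cap(\Gamma_\lambda\cap L^{--}G)\,t^\lambda .
\]
Thus $W$ is a normal Cohen--Macaulay affine variety of dimension $c$. It meets $X_\lambda$ only in the point $o=t^\lambda$. Writing its points as $u\delta u^-t^\lambda$, we see that $\cO(W)$ is generated by the following functions, where $a$ runs over the positive roots:
\begin{equation}\label{coords}
\begin{array}{lll}
\text{coordinates of }u: & \text{weight }-a, & \text{degree}\geq1;\\
\text{coordinates of }\delta: & \text{weight }0, & \text{degree}\geq1;\\
\text{coordinates of }u^-: & \text{weight }a, & \text{degree}>\langle a,\lambda\rangle.
\end{array}
\end{equation}

Put $J=H^c_o(W,\cO)$. On $V\times W$, the local cohomology of $\cO$ along $X_\lambda$ is concentrated in $H^c$, where it equals $\cO(V)\otimes J$. The boundary $\partial=X_\lambda\setminus\Gr_\lambda$ has codimension at least $c+2$ in $X_\mu$. Hence
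\begin{equation}\label{open}
H^j_{X_\lambda}(X_\mu,\cO)\longrightarrow H^j_{\Gr_\lambda}(X_\mu\setminus\partial,\cO)
\end{equation}
is bijective for $j=c$ and injective for $j=c+1$. A $K$-invariant class restricts to a $V$-invariant element of $\cO(V)\otimes J$, and is determined by this restriction. We obtain an injection
\[
r:H_{\lambda,\mu}\hookrightarrow J^T
\]
which preserves degrees and commutes with $F$.

\begin{prop}\label{canonical}
The space $H_{\lambda,\mu}$ contains a nonzero element $e$ of degree $-|\alpha|$. The module $J$ lies in degrees $\leq-|\alpha|$, and for every $n\geq0$ multiplication is a perfect pairing
\[
\cO(W)_n\times J_{-|\alpha|-n}\longrightarrow J_{-|\alpha|}=k\cdot r(e).
\]
\end{prop}

\begin{proof}
For $g\in LG$ put $\mathfrak l_g=\mathrm{Ad}(g)\mathfrak g[[t]]$. Let $\mathcal L$ be the line bundle on $\Gr$ with fibers
\[
\det\bigl(\mathfrak l_1/(\mathfrak l_1\cap\mathfrak l_g)\bigr)\otimes\det\bigl(\mathfrak l_g/(\mathfrak l_1\cap\mathfrak l_g)\bigr)^{-1}.
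\]
Put $q(\nu)=\sum_{a>0}\langle a,\nu\rangle a$. The fiber of $\mathcal L$ at $t^\nu$ has weight $2q(\nu)$ and degree $\sum_{a>0}\langle a,\nu\rangle^2$. For dominant $\nu$, the fiber of $\omega_{\Gr_\nu}^{-2}$ at $t^\nu$ has the same weight, and its degree is smaller by $d_\nu$. The stabilizer of $t^\nu$ is connected with maximal torus $T$, so $\omega_{\Gr_\nu}^{-2}\cong\mathcal L|_{\Gr_\nu}$.

A Schubert curve joins two points $t^\nu$ and $t^{\nu+ja^\vee}$, with tangent weights $\pm a$ for some root $a$. If $\mathcal L$ restricts to $\cO(s)$ on this curve, then $2q(ja^\vee)=\pm sa$. Pairing with $a^\vee$ gives
\[
\pm s=j\sum_{b>0}\langle b,a^\vee\rangle^2\equiv j\langle2\rho,a^\vee\rangle\equiv0\pmod 2 .
\]
By Theorem \ref{schubert}(3) we can write $\mathcal L|_{X_\mu}=\mathcal N^{-2}$. The group $\mathrm{Pic}(\Gr_\nu)$ is torsion free, because $\Gr_\nu$ is smooth and contains an open affine space. So $\mathcal N$ restricts to $\omega_{\Gr_\nu}$ for every dominant $\nu\leq\mu$. By normality, $\omega_{X_\nu}\cong\mathcal N|_{X_\nu}$. In particular $X_\mu$ is Gorenstein, and
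\[
\underline{\Ext}^c_{\cO_{X_\mu}}(\cO_{X_\lambda},\cO_{X_\mu})=\omega_{X_\lambda}\otimes\omega_{X_\mu}^{-1}\cong\cO_{X_\lambda}.
\]
This is the subsheaf of $\mathcal H^c_{X_\lambda}(\cO_{X_\mu})$ killed by the ideal of $X_\lambda$. Its global sections form a line $ke$, stable under $K$ and loop rotation. The character of $K$ on this line is trivial on the center of $G$, which acts trivially on $\Gr$. Hence the character is trivial, and $e\in H_{\lambda,\mu}$.

On $X_\nu$, the linearizations of $\omega_{X_\nu}^{-2}$ and $\mathcal L$ for loop rotation differ by a character. We saw at $t^\nu$ that this character has degree $-d_\nu$. Hence $e$ has degree $(d_\lambda-d_\mu)/2=-|\alpha|$. Finally, $\cO(W)$ is a positively graded Gorenstein ring and $r(e)$ spans the socle of $J$. The remaining assertions are graded local duality.
\end{proof}

\begin{lemm}\label{negative}
If $\lambda<\mu$, then $H^c_{X_\lambda}(X_\mu,\cO)$ and $H^{c+1}_{X_\lambda}(X_\mu,\cO)$ lie in negative degrees.
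\end{lemm}

\begin{proof}
By \eqref{open} we may work along $\Gr_\lambda$. Loop rotation contracts $\Gr_\lambda$ onto the fixed locus $G\,t^\lambda$, so finitely many $G(k)$-translates of $Vt^\lambda$ cover $\Gr_\lambda$. An intersection of such translates is isomorphic to an affine open subset of $V$ that is stable under loop rotation and contains a fixed point. It is therefore the locus $f\neq0$ for a function $f$ of degree $0$. The local cohomology over it is $\cO(V)[1/f]\otimes J$. This lies in negative degrees, since $\cO(V)$ lies in degrees $\leq0$. The \v Cech complex of the covering gives the result.
\end{proof}

\begin{prop}\label{nofixed}
Let $\lambda,\mu\in\Lambda^+$ be arbitrary. Then $H_{\lambda,\mu}=0$ unless $\lambda\leq\mu$, and $\Phi$ has no nonzero fixed vector in $\Ext^1_K(R_\mu,L_\lambda)$.
\end{prop}

\begin{proof}
By \eqref{adj}, the group $E^j=\Ext^j_{\cO_P}(R_\mu,L_\lambda)$ equals $H^{d_\mu-d_\lambda+j}_{X_\lambda\cap X_\mu}(X_\mu,\cO)$. There is an exact sequence, compatible with $\Phi$,
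\[
0\to H^1(K,E^0)\to\Ext^1_K(R_\mu,L_\lambda)\to E^1 .
\]
The outer terms are graded, and $\Phi$ multiplies degrees by $p$. A fixed vector in either of them must therefore have degree $0$. We show that their parts of degree $0$ vanish.

If $\lambda\not\leq\mu$, then $X_\lambda\cap X_\mu$ has dimension at most $d_\lambda-2$. As $X_\mu$ is Cohen--Macaulay, $E^0=E^1=0$. This also proves the first assertion. If $\lambda<\mu$, we apply Lemma \ref{negative}, noting that $H^1(K,E^0)$ is a subquotient of $\cO(K)\otimes E^0$. If $\lambda=\mu$, then $E^1=0$ and $H^1(K,E^0)=\Hom(K,\mathbb G_a)$, whose part of degree $0$ is $\Hom(G,\mathbb G_a)=0$.
\end{proof}

\section{The Satake category as an abelian category}

\begin{theo}\label{A}
Let $\lambda,\mu\in\Lambda^+$.
\begin{enumerate}
\item The functor $h_\mu$ is exact on $\cP$, and there is a natural isomorphism
\[
\Ext^1_{\cP}(\cF,\IC_\mu)\xrightarrow{\ \cong\ }h_\mu(\cF)/(F-1)h_\mu(\cF).
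\]
It sends an extension $\mathcal E$ to the class of $(F-1)y$, where $y\in h_\mu(\mathcal E)$ is any lift of $1_\mu$.
\item The functor $\Ext^2_{\cP}$ is zero.
\item The $\Fp$-vector space $\Ext^1_{\cP}(\IC_\lambda,\IC_\mu)$ has dimension $|k|$ if $\lambda<\mu$, and is zero otherwise.
\end{enumerate}
\end{theo}

The proof rests on a splitting property. Call a surjection $E\to E''$ in $\mathcal C$ \emph{pure} if every equivariant $\cO_P$-linear map from an equivariant coherent sheaf to $E''$ has such a lift to $E$.

\begin{prop}\label{pure}
Every surjection in $\mathcal C$ is pure.
\end{prop}

\begin{proof}
For a dominant $\lambda$ with $X_\lambda\subset X$ and for $E\in\mathcal C$, put
\[
\mathsf T_\lambda(E)=\varprojlim_{\mathcal N}\Ext^1_K(\mathcal N,L_\lambda),
\]
where $\mathcal N$ runs over the equivariant coherent submodules of $E$. An element $\xi\in\mathsf T_\lambda(E)$ can be pulled back along any equivariant map $s$ from a coherent sheaf to $E$, and $s^*\xi$ is additive in $s$. The submodules $\theta(F^*\mathcal N)$ are cofinal. So we may define an operator $\Phi$ on $\mathsf T_\lambda(E)$, natural in $E$, by letting the component of $\Phi\xi$ at $\theta(F^*\mathcal N)$ be $F^*\xi_{\mathcal N}$.

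First we claim that $\mathsf T_\lambda(L_\mu)^{\Phi=1}=0$. If $\xi$ is fixed, then its component at $R_\mu$ is fixed, and so is zero by Proposition \ref{nofixed}. Its components at all the $F^{j*}R_\mu$ then vanish, and these submodules exhaust $L_\mu$.

Next let $\varpi:E\to E_2$ be a pure surjection with kernel $E_1$. We claim that
\begin{equation}\label{Texact}
0\to\mathsf T_\lambda(E_2)\to\mathsf T_\lambda(E)\to\mathsf T_\lambda(E_1)
\end{equation}
is exact. For each equivariant coherent $\mathcal N_2\subset E_2$ choose a lift $s:\mathcal N_2\to E$. The formula $\eta_{\mathcal N_2}=s^*\varpi^*\eta$ gives injectivity. If $\xi\in\mathsf T_\lambda(E)$ restricts to zero on $E_1$, put $\eta_{\mathcal N_2}=s^*\xi$. Two lifts differ by a map to $E_1$, so $\eta$ is a well-defined element of $\mathsf T_\lambda(E_2)$. For $\mathcal N\subset E$ with image $\mathcal N_2$, the map $\mathrm{id}-s\varpi$ sends $\mathcal N$ into $E_1$. Hence $\varpi^*\eta=\xi$, and the claim follows.

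We now prove that a surjection $E\to E''$ is pure by induction on the length of $E$. A composite of pure surjections is pure, so we may assume that the kernel is a simple object $L_\lambda$. The extension defines an element $\xi\in\mathsf T_\lambda(E'')$. It is fixed by $\Phi$, because $\theta$ identifies the extension with its Frobenius pullback. By induction, \eqref{Texact} applies to all subquotients of $E''$. Together with the first claim this gives $\mathsf T_\lambda(E'')^{\Phi=1}=0$. So $\xi=0$, which means that $E\to E''$ is pure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) Exactness of $h_\mu=\Hom_K(R_\mu,\mathsf M(-))$ follows from Proposition \ref{pure}. Hence the lift $y$ exists, and the stated formula defines a natural homomorphism. If the class of $(F-1)y$ is zero, we can choose $y$ fixed by $F$. It then splits the extension, by \eqref{fixed}.

For surjectivity, let $E=\mathsf M(\cF)$ and $x\in\Hom_K(R_\mu,E)$. Consider the map
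\[
E\oplus R_\mu\to F^*(E\oplus R_\mu),\qquad (v,w)\mapsto\bigl(\theta^{-1}(v-x(w)),\,\beta(w)\bigr).
\]
The direct limit of its Frobenius iterates is an equivariant unit $F$-module $E'$. It is an extension of $L_\mu$ by $E$, and so lies in $\mathcal C$. The natural map $y:R_\mu\to E'$ satisfies $y=\Phi y-x$, as required.

(2) By (1), the restriction $\Ext^1(\cF,\IC_\mu)\to\Ext^1(\cF',\IC_\mu)$ is surjective for every inclusion $\cF'\subset\cF$. Every class in $\Ext^2(\cF'',\IC_\mu)$ is the coboundary of a class in $\Ext^1(\cF',\IC_\mu)$ for some such inclusion with quotient $\cF''$. It is therefore zero. Induction on the length of the second argument gives (2).

(3) If $\lambda\not\leq\mu$, then $H_{\lambda,\mu}=0$. If $\lambda=\mu$, the group is $k/(F-1)k=0$. Let $\lambda<\mu$. The space $H_{\lambda,\mu}$ lies in negative degrees, and $F$ is injective on it because $X_\mu$ is Frobenius split. So for $x\neq0$ the element $(F-1)x$ has nonzero components in at least two degrees. Hence the line $ke$ injects into the cokernel of $F-1$, whose dimension is thus at least $|k|$. It is at most $|k|$ because $H_{\lambda,\mu}$ has countable dimension over $k$.
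\end{proof}

\begin{coro}\label{quiver}
Let $Q$ be the quiver with vertex set $\Lambda^+$, with $|k|$ arrows from $\lambda$ to $\mu$ whenever $\lambda<\mu$, and with no other arrows. Then $\cO(M_G)$ is isomorphic to the path coalgebra of $Q$ over $\Fp$. The category $\cP$ is equivalent to that of finite-dimensional representations of $Q$ in which all but finitely many arrows act as zero.
\end{coro}

\begin{proof}
The coalgebra $\cO(M_G)$ is pointed by Theorem \ref{cass}, and its $\Ext$ quiver is $Q$. By \cite{CM} it embeds in the path coalgebra of $Q$, with image containing the vertices and arrows. The induced functor on finite-dimensional comodules satisfies the hypotheses of Lemma \ref{compare}. It is therefore an equivalence, and the embedding is surjective.
\end{proof}

\section{The unit group of $M_G$}

\subsection{Graded difference modules}\label{s51}

Let $(\cZ,\sigma)$ be the $\Lambda$-graded difference ring of the introduction. Let $\cD$ be the category of finite free $\Lambda$-graded $\cZ$-modules $D$ with a grading-preserving $\sigma$-linear endomorphism $\sigma_D$ whose linearization $\sigma^*D\to D$ is bijective. It has tensor products and duals. For $\lambda\in\Lambda$, let $\cZ(\lambda)\in\cD$ be free on one fixed generator, placed in the component indexed by $\lambda$. Directly from the definitions, the morphisms and the extensions from $\cZ(\mu)$ to $\cZ(\lambda)$ are given by
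\begin{equation}\label{Dext}
\Hom=\ker(\sigma-1\mid\cZ_{\mu-\lambda}),\qquad
\Ext^1=\mathrm{coker}(\sigma-1\mid\cZ_{\mu-\lambda}).
\end{equation}
The first group is $\Fp$ if $\lambda=\mu$ and is zero otherwise.

Every $D\in\cD$ is an iterated extension of objects $\cZ(\lambda)$. Indeed, if $\lambda$ is minimal with $D_\lambda\neq0$, then $\sigma_D$ is bijective on $D_\lambda$. It has a nonzero fixed vector there, and this vector is part of a homogeneous basis of $D$. Iterated extensions of objects with endomorphism ring $\Fp$ and no other morphisms between them form an abelian category with these as simple objects \cite[\S1.2]{Ri}. So $\cD$ is a Tannakian category over $\Fp$, with fiber functor
\[
D\mapsto\bigl(D/(x_{i,n})D\bigr)^{\sigma_D=1}.
\]
Let $\Pi_G$ be its Tannakian group. The grading of the fiber functor and the objects $\cZ(\lambda)$ exhibit $\Pi_G$ as the semidirect product of the split torus dual to $T$ with a pro-unipotent group.

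\begin{theo}\label{B}
There is an equivalence of symmetric monoidal categories $\Rep_{\Fp}(M_G^\times)\cong\cD$ which sends $\IC_\lambda$ to the dual of $\cZ(\lambda)$. It induces an isomorphism $M_G^\times\cong\Pi_G$ of group schemes over $\Fp$.
\end{theo}

\begin{rema}
Sending $x_{i,n}$ to $t^{-n}$ identifies $(\cZ_{\alpha_i},\sigma)$ with $(k((t))/k[[t]],F)$. So for $\mu-\lambda=\alpha_i$, the group $\Ext^1$ in \eqref{Dext} is $H^1(k((t)),\Fp)$.
\end{rema}

The next two subsections prepare the proof.

\subsection{Convolution of invariant classes}\label{s52}

Let $x\in h_\mu(\cF)$ and $y\in h_{\mu'}(\cG)$, and put $d=d_{\mu+\mu'}$. Locally over the first factor, the convolution space is a product and $\cF\tbox\cG$ is an exterior product. The exterior products of $x$ and $y$ in two such trivializations agree, because $y$ is invariant. By \eqref{neg} they glue to a morphism
\[
x\tbox y:\cF\tbox\cG\to\cO_{X_\mu\ttimes X_{\mu'}}[d],
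\]
which is invariant because $x$ is. Applying $Rm_*$ and Theorem \ref{schubert}(2), we obtain
\[
x*y\in h_{\mu+\mu'}(\cF*\cG).
\]
This product is $k$-bilinear and natural in $\cF$ and $\cG$. It satisfies $F(x*y)=Fx*Fy$ and $1_\mu*1_{\mu'}=1_{\mu+\mu'}$, and $1_0$ is a unit. It is associative, since both triple products are obtained by the same construction on the triple convolution space.

\begin{lemm}\label{comm}
The commutativity constraint $\cF*\cG\cong\cG*\cF$ identifies $x*y$ with $y*x$.
\end{lemm}

\begin{proof}
Let $S=\mathbb A^2$, let $\Delta$ be its diagonal, with equation $z=0$, and let $\Gr_S$ be the Beilinson--Drinfeld Grassmannian. Global convolution gives a constructible complex $\mathcal K$ on $\Gr_S$, with fibers $\cF\boxtimes\cG$ away from $\Delta$ and $\cF*\cG$ along $\Delta$. Convolution in the other order gives a complex $\mathcal K'$. The flip over $S\setminus\Delta$ extends to an isomorphism $\mathcal K\cong\mathcal K'$. Its fiber at the origin is the commutativity constraint, up to the usual parity sign \cite{MV, Ca}.

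Consider the direct image on $\Gr_S$ of the structure sheaf of the global version of $X_\mu\ttimes X_{\mu'}$. By base change and Theorem \ref{schubert}(2), its derived restriction to each fiber is the structure sheaf of a subvariety. So it is a sheaf, flat over $S$ and generated by $1$. It is therefore $\cO_Y$, where $Y$ is the closure of $X_\mu\times X_{\mu'}\times(S\setminus\Delta)$, and $Y_\Delta=X_{\mu+\mu'}\times\Delta$. The other order gives the same $Y$.

Our construction of the product works over $S$, in either order. It gives two morphisms $\mathcal K\to\cO_Y[d]$, with fibers $x*y$ and $y*x$ at the origin. Away from $\Delta$ they agree up to the sign $(-1)^{d_\mu d_{\mu'}}$ that comes from exchanging the shifts, and this is the parity sign above. After this correction their difference is killed by a power of $z$, since $\mathcal K$ is constructible. But $z$ is injective on $\Hom(\mathcal K,\cO_Y[d])$. Indeed, its kernel is a quotient of $\Hom(\mathcal K|_\Delta,\cO_{Y_\Delta}[d-1])$, which vanishes by \eqref{neg} because $\mathcal K|_\Delta[1]$ is perverse. So the difference is zero.
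\end{proof}

\subsection{The ring of stable classes}\label{s53}

We make $\Lambda^+$ a directed set by letting $\nu'$ follow $\nu$ when $\nu'-\nu$ is dominant. For $\alpha\geq0$ put
\[
Z_\alpha=\varinjlim_\nu H_{\nu,\nu+\alpha},
\]
where $\nu$ and $\nu+\alpha$ are dominant and the transition maps are $s\mapsto s*1_{\nu'}$. By subsection \ref{s52}, $Z=\bigoplus_\alpha Z_\alpha$ is a commutative $k$-algebra with a ring endomorphism $F$.

\begin{prop}\label{ring}
There is an isomorphism of $\Lambda$-graded $k$-algebras $\cZ\cong Z$ which carries $\sigma$ to $F$.
\end{prop}

We prove this by letting certain functions on the slices act on $Z$. Let $\lambda\leq\mu$ and $\alpha=\mu-\lambda=\sum\ell_i\alpha_i$, and keep the notation of Section 3. Choose fundamental weights $\varpi_i\in X^*(T)$. For a point $ht^\lambda$ of $V\times W$, where $h\in\Gamma_\lambda$ has Cartan part $\delta$, put
\[
A_i=\varpi_i(\delta)^{-1}=1+\sum_{j\geq1}A_{i,j}t^{-j}.
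\]
The function $A_{i,j}$ is invariant under $V$ and has weight $0$ and degree $j$. In the simple representation with lowest weight $-\varpi_i$, the diagonal entry of $ht^\lambda$ at that weight is $A_it^{-\langle\varpi_i,\lambda\rangle}$. On $X_\mu$ all matrix entries have valuation at least $-\langle\varpi_i,\mu\rangle$. Hence $A_{i,j}=0$ for $j>\ell_i$, and we get a graded homomorphism to $\cO(W)$ from the polynomial ring
\[
\mathsf S_\alpha=k[A_{i,j}\mid i\in I,\ 1\leq j\leq\ell_i].
\]
By writing $A_i=\prod_{j=1}^{\ell_i}(1+z_{i,j}t^{-1})$, we regard $\mathsf S_\alpha$ as the ring of polynomials that are symmetric in each set of variables $z_{i,\bullet}$. Splitting the variables into two groups gives a homomorphism $\mathsf S_{\alpha+\alpha'}\to\mathsf S_\alpha\otimes\mathsf S_{\alpha'}$, which we write as $f\mapsto\sum f'\otimes f''$. It sends $A_i$ to $A_i\otimes A_i$.

Call $\lambda$ \emph{$n$-deep} if $\langle a,\lambda\rangle>n$ for all $a>0$.

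\begin{lemm}\label{deep}
If $\lambda$ is $n$-deep, then $u^-=1$ modulo the ideal $\cO(W)_{>n}$, and $(\mathsf S_\alpha)_n\to\cO(W)_n^T$ is surjective.
\end{lemm}

\begin{proof}
The first assertion is contained in \eqref{coords}. A monomial of degree $n$ in the functions \eqref{coords} involves no coordinate of $u^-$. If it has weight $0$, it then involves no coordinate of $u$ either. The $\varpi_i$ and the characters of $G$ generate $X^*(T)$, and the latter are trivial on $\delta$ because $W$ is reduced. So the coordinates of $\delta$ are polynomials in the $A_{i,j}$.
\end{proof}

\begin{lemm}\label{action}
Let $s\in H_{\lambda,\mu}$ have degree $-|\alpha|-n$, and suppose that $\lambda$ is $n$-deep. For every $f\in\mathsf S_\alpha$ there is a unique element $f\cdot s\in H_{\lambda,\mu}$ with $r(f\cdot s)=f\,r(s)$.
\end{lemm}

\begin{proof}
We may assume that $f$ is homogeneous. Put $\xi=f\,r(s)\in J$, and consider the class $\tilde\xi=1\otimes\xi$ on $V\times W$. Let $\Sigma\subset K$ be the stabilizer of $t^\lambda$. Pulling back $\tilde\xi$ by the action map $\Sigma\times W\to X_\mu$ gives an element $\eta\in\cO(\Sigma)\otimes J$. We claim that $\eta=1\otimes\xi$.

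As $\lambda$ is regular, $\Sigma$ is the product of the images $\Sigma^-,\Sigma^0,\Sigma^+$ of $L^+U^-$, $L^+T$ and $t^\lambda L^+U\,t^{-\lambda}$. Let $T$ act on $\Sigma$ by conjugation. Then $\eta$ has weight $0$ and degree at least $-|\alpha|-n$. All functions on $\Sigma$ have degree $\leq0$, and the coordinates of $\Sigma^+$ have degree $<-n$. So the latter do not occur in $\eta$. By Proposition \ref{canonical} and \eqref{coords}, the weights of $J$ in degrees $\geq-|\alpha|-n$ are sums of positive roots, possibly empty. The coordinates of $\Sigma^-$ have positive roots as weights, so they do not occur either. It thus suffices to prove the claim on $\Sigma^0\times W$.

Since $s$ is invariant and $r(s)$ is killed by $\cO(W)_{>n}$, it is enough to show that $f(\tau w)=f(w)$ modulo this ideal, for $\tau\in L^+T$ and $w\in W$. Modulo the ideal we have $w=u\delta t^\lambda$, with $u$ and $\delta$ polynomial in $t^{-1}$. Hence $\tau w=\delta u't^\lambda$ in $\Gr$ for some $u'\in LU$. Using $LU=L^{--}U\cdot L^+U$, we may take $u'$ in $t^\lambda L^{--}U\,t^{-\lambda}$. Then $\delta u'$ lies in $\Gamma_\lambda$ and has Cartan part $\delta$. This proves the claim.

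The product $K^\circ=V\Sigma\cong V\times\Sigma$ is the preimage of $Vt^\lambda$ in $K$. By the claim, the pullback of $\tilde\xi$ to $K^\circ\times W$ is $1\otimes\xi$. For $g\in K(k)$, it follows that $g^*\tilde\xi=\tilde\xi$ over $(V\cap g^{-1}K^\circ)t^\lambda$, which is the intersection of their domains. So the translates of $\tilde\xi$ glue to an invariant class along $\Gr_\lambda$. By \eqref{open} this is an element of $H_{\lambda,\mu}$. It is unique because $r$ is injective.
\end{proof}

Now take a second pair $\lambda'\leq\mu'$. We use a prime for the objects attached to it, and a double prime for those attached to $\lambda''=\lambda+\lambda'\leq\mu''=\mu+\mu'$.

\begin{lemm}\label{product}
The product $H_{\lambda,\mu}\times H_{\lambda',\mu'}\to H_{\lambda'',\mu''}$ adds degrees, and $e*e'\neq0$. If $s$ and $s'$ both satisfy the hypothesis of Lemma \ref{action}, then
\[
f\cdot(s*s')=\sum(f'\cdot s)*(f''\cdot s')\qquad\text{for }f\in\mathsf S_{\alpha+\alpha'}.
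\]
\end{lemm}

\begin{proof}
Put $\tilde X=X_\mu\ttimes X_{\mu'}$ and $\tilde Y=X_\lambda\ttimes X_{\lambda'}$. The morphism $s\tbox s'$ is a class in $H^{c''}_{\tilde Y}(\tilde X,\cO)$, and $s*s'$ is its image in
\[
H^{c''}_{m^{-1}(X_{\lambda''})}(\tilde X,\cO)=H^{c''}_{X_{\lambda''}}(X_{\mu''},\cO).
\]
Let $\tilde W=m^{-1}(W'')$. Then $m^{-1}(V''\times W'')=V''\times\tilde W$. This open set meets $\tilde Y$ in $V''\times\{\tilde o\}$, where $\tilde o=[t^\lambda,t^{\lambda'}]$.

Consider the map $W\times W'\to\tilde X$ given by $(ht^\lambda,h't^{\lambda'})\mapsto[ht^\lambda,h't^{\lambda'}]$. Let $\gamma$ be the action of $\mathbb G_m$ in which $\epsilon$ acts by $t\mapsto\epsilon t$ followed by left multiplication by $\lambda(\epsilon)^{-1}$. The map is equivariant if $\mathbb G_m$ acts by $\gamma$ on $\tilde X$ and $W$, and by loop rotation on $W'$. By \eqref{coords}, $\gamma$ defines positive gradings on $\cO(W)$ and $\cO(W'')$. On vectors of weight $0$ it agrees with loop rotation. In particular $W\times W'$ is contracted to $(o,o')$, so it maps into $V''\times\tilde W$. Projection gives an equivariant map
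\[
j:W\times W'\to\tilde W .
\]
Near $\tilde o$, the variety $\tilde X$ is both $(V\times V')\times(W\times W')$ and $V''\times\tilde W$, and in both descriptions the first factor is $\tilde Y$. So $j$ is bijective on Zariski tangent spaces at $(o,o')$. Its source and target are normal of the same dimension, so it induces an isomorphism of complete local rings there. We can therefore define
\[
\psi:J\otimes J'\cong H^{c''}_{\tilde o}(\tilde W,\cO)\longrightarrow H^{c''}_{m^{-1}(o'')}(\tilde W,\cO)=J''.
\]
This map is $\cO(W'')$-linear and respects the gradings just introduced. The class $s\tbox s'$ is $V''$-invariant and restricts to $r(s)\otimes r(s')$ on $W\times W'$. Hence
\[
r(s*s')=\psi(r(s)\otimes r(s')),
\]
and the product adds degrees.

By Grothendieck duality, $m_*\omega_{\tilde W}=\omega_{W''}$, and $\psi$ is dual to the map taking a section of $\omega_{\tilde W}$ to its germ at $\tilde o$. That map is injective because $\tilde W$ is integral. So $\psi$ is surjective. Its source and target both have top degree $-|\alpha|-|\alpha'|$, spanned by $r(e)\otimes r(e')$ and by $r(e'')$ respectively. Thus $e*e'\neq0$.

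For the last formula, let $s$ have degree $-|\alpha|-n$. We may compute the pullback of $f$ to $W\times W'$ modulo $\cO(W)_{>n}$, since this ideal kills $r(s)$. Then $h=u\delta$, and the image of our point under $m$ is
\[
u\delta\,(t^\lambda h't^{-\lambda})\,t^{\lambda''}.
\]
Both $u\delta$ and $t^\lambda h't^{-\lambda}$ lie in $\Gamma_{\lambda''}$, and their product has Cartan part $\delta\delta'$. So $f$ pulls back to $\sum f'\otimes f''$, and the formula follows from the linearity of $\psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ring}]
Each homogeneous element of $Z_\alpha$ has a representative for which $\lambda$ is as deep as we like. By Lemma \ref{product}, applied with $s'=1_{\nu}$ for regular $\nu$, the operation of Lemma \ref{action} makes $Z_\alpha$ a graded $\mathsf S_\alpha$-module. The same lemma shows that the top part of $Z_\alpha$, of degree $-|\alpha|$, is a line, and that products of nonzero top elements are nonzero. By Proposition \ref{canonical} and Lemma \ref{deep}, the pairing
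\begin{equation}\label{pairing}
(\mathsf S_\alpha)_n\times(Z_\alpha)_{-|\alpha|-n}\longrightarrow(Z_\alpha)_{-|\alpha|}\cong k
\end{equation}
embeds $Z_\alpha$ in the graded dual of $\mathsf S_\alpha$. Moreover $F$ is injective on $Z$, as it is on each $H_{\lambda,\mu}$, and $F(f\cdot s)=f^p\cdot Fs$.

Take first $\alpha=\alpha_i$, so that $\mathsf S_\alpha=k[z]$. Applying powers of $F$ to a top element gives nonzero elements of $Z_{\alpha_i}$ of degree $-p^j$ for every $j$. The submodule $Z_{\alpha_i}$ is therefore the whole graded dual of $k[z]$. It has a basis $x_{i,n}$ $(n\geq1)$, where $x_{i,n}$ has degree $-n$ and $z\cdot x_{i,n+1}=x_{i,n}$. We have $Fx_{i,n}=\kappa_nx_{i,pn}$ with $\kappa_n\neq0$. The relation $F(z\cdot s)=z^p\cdot Fs$ shows that $\kappa_n$ does not depend on $n$. After multiplying the basis by a scalar we may assume that $\kappa_n=1$.

This defines a homomorphism $\cZ\to Z$ carrying $\sigma$ to $F$. For $\alpha=\sum\ell_i\alpha_i$, normalize \eqref{pairing} by the top element $\prod x_{i,1}^{\ell_i}$. By Lemma \ref{product}, the pairing of $f\in\mathsf S_\alpha$ with a monomial $\prod_i\prod_{j=1}^{\ell_i}x_{i,n_{ij}}$ is the coefficient of $\prod z_{i,j}^{n_{ij}-1}$ in $f$. So the monomials of $\cZ_\alpha$ map to the basis of the graded dual of $\mathsf S_\alpha$ that is dual to the products of monomial symmetric polynomials. Since $Z_\alpha$ embeds in this graded dual, $\cZ_\alpha\to Z_\alpha$ is bijective.
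\end{proof}

\subsection{The tensor equivalence}\label{s54}

\begin{proof}[Proof of Theorem \ref{B}]
Identify $Z$ with $\cZ$. For $\cF\in\cP$ put
\[
\Theta(\cF)=\bigoplus_{\mu\in\Lambda}\ \varinjlim_\nu\ h_{\mu+\nu}(\cF*\IC_\nu),
\]
with transition maps $x\mapsto x*1_{\nu'}$. Convolution and $F$ make this a graded $\cZ$-module with a $\sigma$-linear endomorphism. The contravariant functor $\Theta$ is exact by Theorem \ref{A}(1), and $\Theta(\IC_\lambda)=\cZ(\lambda)$. Since $\cD$ is closed under extensions, $\Theta$ takes values in $\cD$.

The product of subsection \ref{s52} gives a natural map
\[
\Theta(\cF)\otimes_{\cZ}\Theta(\cG)\longrightarrow\Theta(\cF*\cG).
\]
It is well defined and compatible with the associativity and commutativity constraints, by the associativity of the product and Lemma \ref{comm}. Both sides are exact in each variable, and the map is bijective on simple objects. So it is always bijective, and $\Theta$ is symmetric monoidal.

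Let $\chi_\nu\in\cO(M_G)$ be the character by which $M_G$ acts on $\IC_\nu$. Every representation of $M_G$ is triangular with diagonal entries among the $\chi_\nu$. So a point of $M_G$ is a unit exactly when all the $\chi_\nu$ are invertible at it. Hence $\cO(M_G^\times)$ is the direct limit of copies of $\cO(M_G)$ along the coalgebra maps given by multiplication by the $\chi_\nu$. It follows that $\Rep(M_G^\times)$ is the filtered direct limit of copies of $\cP$ along the exact functors $-*\IC_\nu$. In particular $\Ext^2$ vanishes on it, its simple objects are indexed by $\Lambda$, and its groups $\Hom$ and $\Ext^1$ are direct limits of those of $\cP$.

Each $\Theta(\IC_\nu)$ is invertible, so $\Theta$ extends to an exact contravariant symmetric monoidal functor $\Rep(M_G^\times)\to\cD$. This functor is bijective on simple objects and on the morphisms between them. By Theorem \ref{A}(1), the group $\Ext^1$ from the simple object indexed by $\lambda$ to the one indexed by $\mu$ is
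\[
\varinjlim_\nu H_{\lambda+\nu,\mu+\nu}/(F-1)=\cZ_{\mu-\lambda}/(\sigma-1).
\]
Here the class of an extension is found by lifting the generator $1_{\mu+\nu}$ and applying $F-1$. The same rule computes the class of its image in \eqref{Dext}. So $\Theta$ is bijective on $\Ext^1$ between simple objects. By Lemma \ref{compare}, $\Theta$ followed by duality in $\cD$ is an equivalence.

It remains to compare the two fiber functors on $\cD$. A representation of a finite \'etale quotient of $\Pi_G$ has only trivial composition factors, since $\Lambda$ is torsion free. It is then trivial, since $\Ext^1(\cZ(0),\cZ(0))=0$. So $\Pi_G$ is connected. The tensor isomorphisms between two fiber functors form a torsor under $\Pi_G$, which is an inverse limit of torsors under connected algebraic groups over $\Fp$. By Lang's theorem, applied to the reduced subschemes, each of these has a finite nonempty set of $\Fp$-points. Hence the limit has an $\Fp$-point, and $M_G^\times\cong\Pi_G$.
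\end{proof}

\subsection{Arbitrary reductive groups}\label{s55}

\begin{prop}
Parts (2) and (3) of Theorem \ref{A}, Corollary \ref{quiver} and Theorem \ref{B} hold for every connected reductive group $G$.
\end{prop}

\begin{proof}
Choose a central extension $1\to C\to G'\to G\to1$ in which $C$ is a torus and the derived group of $G'$ is simply connected. On each connected component, $\Gr_{G'}\to\Gr_G$ is a universal homeomorphism onto a component, matching the Schubert varieties and the dominance orders (see \cite{HLR}). The map $L^+G'\to L^+G$ is surjective with pro-smooth connected kernel. So direct image is a symmetric monoidal functor $\cP_{G'}\to\cP_G$, compatible with cohomology, which is an equivalence on each component. This proves the assertions on the abelian category.

The algebra $\cO(M_{G'})$ is graded by the set $\pi_1(G')$ of components, and $\cO(M_{G'})\to\cO(M_G)$ maps each graded piece bijectively onto a graded piece. The group $X_*(C)$ acts freely on $\pi_1(G')$ with quotient $\pi_1(G)$. Hence $M_G$ is the submonoid of $M_{G'}$ on which $\chi_\nu=1$ for all $\nu\in X_*(C)$. Coarsening the grading gives a tensor functor $\cD_{G'}\to\cD_G$ which is an equivalence on each coset of the coroot lattice. For the same reason, $\Pi_G$ is the common kernel in $\Pi_{G'}$ of the characters $\cZ(\nu)$ with $\nu\in X_*(C)$. The isomorphism $M_{G'}^\times\cong\Pi_{G'}$ therefore restricts to an isomorphism $M_G^\times\cong\Pi_G$, and this gives the equivalence of categories.
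\end{proof}

\end{document}
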